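\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amscd,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\MT}{\mathbf{MT}\theta}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GW}{\mathcal{GW}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Uni}{\mathrm{Unimod}_\theta}
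\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\moddd}{/\!\!/}
\newcommand{\nat}{\mathbin{\natural}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Monoids of moduli spaces of odd-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Galatius and Randal-Williams showed that in even dimensions the classifying space of the cobordism category can be recovered from a homotopy commutative monoid of highly connected manifolds. By a theorem of Ebert this fails in odd dimensions. We determine the failure in all dimensions $2n+1\geq 7$, for all tangential structures $\theta$ with $n$-connected base. The group completion of the monoid is the homotopy pullback of $\Omega^\infty\MT$ and the group completion of a monoid of chain complexes, over a Grothendieck--Witt space of the integers.

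As a consequence we describe the stable integral homology of the diffeomorphism groups of $\#^g S^n\times S^{n+1}$, and compute their stable rational cohomology in all degrees. The latter was known in degrees at most $n-3$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

We begin with an outline of the objects to be compared, leaving the full definitions to \S\ref{sec:cob}. A tangential structure $\theta:\X\to BO(d)$ determines a category $\cC_\theta$ of $d$-dimensional cobordisms and a Thom spectrum $\MT$, and $B\cC_\theta\simeq\Omega^{\infty-1}\MT$ by \cite{GMTW}. Galatius and Randal-Williams \cite{GRW10} proved that if $d=2$, $\X$ is path connected and $S^2$ admits a $\theta$-structure, then each component of $B\cC_\theta$ is the classifying space of a homotopy commutative monoid of connected surfaces. They later obtained analogues in all even dimensions \cite{GRW14,GRW17}.

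In odd dimensions the statement is false. Ebert \cite{Ebert} showed that the classes $\kappa_{L_m}\in H^*(\Omega^\infty\MT;\Q)$ associated to the Hirzebruch polynomials vanish on every bundle of closed oriented odd-dimensional manifolds. The purpose of this paper is to prove what holds instead. \emph{Throughout, $d=2n+1\geq7$ and $\X$ is $n$-connected.}

\begin{definition}\label{def:monoids}
Let
\[
\cM=\coprod_N B\Diff_\theta(N,\partial N)
\]
be the moduli space of compact $(n-1)$-connected $\theta$-manifolds of dimension $d$ with the same boundary as the framed cube. It is a homotopy commutative monoid under boundary connected sum. Let $U_g$ be $\#^g S^n\times S^{n+1}$ with an open disc removed, with the $\theta$-structure induced by the standard framing (\S\ref{sec:splitting}). Let $\cU\subset\cM$ consist of the boundary connected sums of some $U_g$ with a contractible $\theta$-manifold.
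\end{definition}

The reduced cochains of $N\in\cM$ form a complex of free abelian groups in degrees $n$ and $n+1$. This complex carries Poincar\'e duality, and a refinement of it which records the normal bundles of spheres. We express this as a Poincar\'e structure $Q_d$ on the perfect derived category of $\Z$, in the sense of \cite{CDH1}. Write $\GW(Q_d)$ for its Grothendieck--Witt space, and $\cM^\alg$ for the monoid of Poincar\'e objects concentrated in degrees $n$ and $n+1$. Our main result is the following.

\begin{MainThm}\label{thm:A}
Taking cochains gives a homotopy cartesian square
\[
\begin{CD}
\Omega B\cM @>>> \Omega^\infty\MT\\
@VVV @VVV\\
\Omega B\cM^\alg @>>> \GW(Q_d).
\end{CD}
\]
\end{MainThm}

In the even-dimensional version of this square both horizontal maps are equivalences, by \cite{GRW14} and \cite{HS}. Theorem~\ref{thm:A} says that in odd dimensions they have the same homotopy fibre. For $\X=BO(d)\langle n\rangle$, the $n$-connected cover, and $n\geq4$, $n\neq7$, Hebestreit and Perlmutter \cite{HP} proved that $\Omega B\cM$ is an infinite loop space and asked for its homotopy type. They anticipated a role for Grothendieck--Witt theory, without making a precise conjecture.

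For the submonoid $\cU$ the answer can be given in classical terms. Let $\X_k$ be the homotopy pullback of $\X\to BO\leftarrow BO(k)$. Following Wall \cite{Wall}, let $\Uni$ be the groupoid of triples $(F,\lambda,\mu)$ of the following kind. The pair $(F,\lambda)$ is a unimodular $(-1)^{n+1}$-symmetric form over $\Z$, and $\mu:F\to\pi_{n+1}(\X_{n+1})$ is a function such that $\mu(x)$ has Euler number $\lambda(x,x)$ and
\[
\mu(x+y)=\mu(x)+\mu(y)+\lambda(x,y)[TS^{n+1}].
\]
This groupoid is a monoid under orthogonal sum.

\begin{MainThm}\label{thm:B}
The square
\[
\begin{CD}
\Omega B\cU @>>> \Omega^\infty\MT\\
@VVV @VVV\\
K(\Z) @>{\hyp}>> \GW(Q_d)
\end{CD}
\]
is homotopy cartesian. Consequently there is a homotopy fibre sequence
\[
\Omega B\,\Uni\lra\Omega B\cU\lra\Omega^\infty\MT.
\]
\end{MainThm}

\subsection{Stabilisation and the analogue of Mumford's conjecture}

The manifold $U_2$ defines a point $u\in\cU$. (For some $\theta$ the structure on $\partial U_1$ is not the standard one.) If $\cU$ acts on a space $X$, we write $X_\infty$ for the mapping telescope of $u$.

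Let $P$ be an $(n-1)$-connected $2n$-dimensional $\theta$-manifold with standard spherical boundary. Let $\cN(P)$ be the moduli space of $(n-1)$-connected $\theta$-cobordisms from the disc to $P$. Let $\cN^\alg(P)$ be the space of algebraic null-bordisms of the cochains of $P$ which are concentrated in degrees $n$ and $n+1$.

\begin{MainThm}\label{thm:C}
If $\cN(P)$ is non-empty, there is an integral homology equivalence
\[
\cN(P)_\infty\lra\cN^\alg(P)_\infty\times^h_{\GW(Q_d)}\Omega^\infty\MT.
\]
\end{MainThm}

Now let $\X=BO(d)\langle n\rangle$. The components of $\cM$ are then spaces $B\Diff(N,\partial N)$, so Theorem~\ref{thm:B} describes the stable integral homology of $B\Diff(U_g,\partial U_g)$. In \S\ref{sec:applications} we deduce that its stable rational cohomology is the exterior algebra on the classes $\kappa_c$, where $c$ runs through a basis of
\[
\bigoplus_{4m>2n+2}H^{4m}(BO(d)\langle n\rangle;\Q)/\Q L_m.
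\]
Thus Ebert's relations are the only ones above degree $1$. Ebert and Reinhold \cite{ER} proved this in degrees at most $n-3$, using surgery and pseudoisotopy theory. We use neither the surgery exact sequence nor Igusa's theorem, and there is no bound on the degree.

Stable homology in odd dimensions was previously known when part of the boundary is allowed to move \cite{BP,LF,LFN}; here the whole boundary is fixed. We do not treat $d=3$ or $5$, nor tangential structures whose base is not $n$-connected. In particular we do not reach the generality which \cite{GRW17} attains in even dimensions.

\subsection{Method of proof}

We show that, modulo $\cU$, a null-bordism without torsion is determined up to an acyclic space of choices by a Lagrangian with some extra data. This holds both algebraically (\S\ref{sec:algebra}) and geometrically (\S\ref{sec:geometry}). In \S\ref{sec:proofs} we remove torsion by a cofinality argument, and use duality to identify the fibre of the cochain functor.

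The use of Lagrangians comes from \cite{HP}. The resolution by dual spheres in \S\ref{sec:geometry}, and the use of unused summands at infinity to contract it, are adapted from \cite{GRW17,GRW18}. The Poincar\'e structure is a form of Weiss's chain bundle theory \cite{Weiss}, and the passage from geometric to algebraic cobordism categories is described in \cite{CDH2,HS}. A relative of Proposition~\ref{prop:alg} appears in \cite{LFN}.

\section{Cobordism categories}\label{sec:cob}

Categories are $\infty$-categories, and limits and colimits are homotopy limits and colimits. A map is \emph{acyclic} if its homotopy fibres have the homology of a point. Acyclic maps are closed under base change and colimits. An acyclic map whose source has solvable fundamental groups is a weak equivalence.

\subsection{Manifolds}

Fix a $\theta$-structure on $\R^d$, so that every framed $d$-manifold acquires a $\theta$-structure.

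\begin{definition}
An object of $\cC$ is a compact $(n-1)$-connected $2n$-manifold $P$, with a $\theta$-structure on $\varepsilon^1\oplus TP$, which agrees near its boundary with the framed cube $D=I^{2n}$. The space $\cC(P,P')$ is the moduli space of $(n-1)$-connected $\theta$-cobordisms $W$ from $P$ to $P'$ which agree with $I\times D$ near the vertical boundary $\partial_vW=I\times\partial D$.
\end{definition}

Gluing in a disc $L$ identifies $\cC$ with the category $\cC_{\theta,L}^{n-1,n-1}$ of \cite{GRW14}. Its inclusion into $\cC_\theta$ is an equivalence on classifying spaces by \cite[Corollary 2.17, Theorems 3.1 and 4.1]{GRW14}, which hold for either parity of $d$. Hence $B\cC\simeq\Omega^{\infty-1}\MT$. We have $\cN(P)=\cC(D,P)$ and $\cM=\cN(D)$.

Placing cubes side by side gives a monoidal structure $\natural$ with unit $D$. Every object $P$ has a dual $P^\vee$, its mirror image, with evaluation and coevaluation obtained by bending $I\times P$. By the $h$-cobordism theorem, a contractible morphism between contractible objects is invertible.

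A \emph{$\theta$-embedding} is a codimension zero embedding together with a path from the induced $\theta$-structure to the given one. For $W'\in\cC(P',P)$, the fibre of the composition map $\cC(P'',P')\to\cC(P'',P)$ over $W$ is the space of $\theta$-embeddings $W'\to W$, relative to $P$, with $(n-1)$-connected complement. This follows from isotopy extension.

\subsection{Chain complexes}\label{sec:chains}

The letter $F$ denotes a finitely generated free abelian group, and $F[-k]$ is $F$ placed in cohomological degree $k$. The symmetric Poincar\'e structure on perfect $\Z$-complexes is $Q^s(Y)=\hom(Y\otimes Y,\Z)^{hC_2}$. It maps to
\[
\hom(Y\otimes Y,\Z)^{tC_2}\simeq\hom(Y,\Z^{tC_2}),
\]
for a certain $\Z$-module structure on $\Z^{tC_2}$. A map of modules $\Lambda\to\Z^{tC_2}$ defines by pullback a Poincar\'e structure $Q^\Lambda$ \cite[\S3.2]{CDH1}, and there is a fibre sequence
\begin{equation}\label{eq:Q}
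\hom(Y\otimes Y,\Z)_{hC_2}\lra Q^\Lambda(Y)\lra\hom(Y,\Lambda).
\end{equation}

For a finite pointed space $X$, the diagonal gives a natural map $\Z\otimes X\to Q^s(\widetilde C^*X)$. Its composite to $\Z^{tC_2}\otimes X$ is a transformation between functors which preserve finite colimits, so is induced by a map of spectra $c:\Z\to\Z^{tC_2}$. Let $\T=\Sigma^d\MT$. Composing its Thom class with $c$ and extending linearly gives
\[
\gamma:C_*(\X)\simeq\Z\otimes\T\lra\Z^{tC_2}.
\]
Factor $\gamma$ through the module $\Lambda'$ for which $\fib(\Lambda'\to\Z^{tC_2})=\tau_{\leq n+1}\fib(\gamma)$. By construction there is a natural map
\begin{equation}\label{eq:construction}
\T\otimes X\lra Q^{\Lambda'}(\widetilde C^*X).
\end{equation}

Put $\Lambda=\tau_{\geq1}\Lambda'$ and $Q_m=\Sigma^{-m}Q^\Lambda$. The module $\Lambda$ is $(n+1)$-connective, $\pi_{n+1}\Lambda=H_{n+1}(\X)$, and $\pi_{n+2}\Lambda$ is a quotient of $H_{n+2}(\X)$. Since $\Lambda'/\Lambda=\Z$, the structures $Q_m$ and $\Sigma^{-m}Q^{\Lambda'}$ have the same space of forms on a free complex concentrated in degrees less than $m$. Write
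\[
\Gamma_k(F)=\pi_0Q_{2k}(F[-k]),\qquad\Gamma_k=\Gamma_k(\Z),\qquad\Pi=\ker(\Gamma_{n+1}\to\Z),
\]
where the last map takes the underlying bilinear form.

\begin{lemma}\label{lem:Q}
The spectrum $Q_{2n+2}(F[-n-1])$ has homotopy only in degree $0$, and $Q_{2n}(F[-n])$ only in degrees $0$ and $1$. Moreover
\[
\pi_1Q_{2n}(F[-n])=\pi_0Q_d(F[-n])=\Hom(F,\Pi).
\]
\end{lemma}

\begin{proof}
For $k\leq n+1$ the spectrum $Q_{2k}(F[-k])$ is connective by \eqref{eq:Q}. It maps to the $0$-truncated spectrum of symmetric forms with $(n+1-k)$-truncated fibre. This proves the first claim. The fibre sequence $\Sigma Q(\Sigma Y)\to Q(Y)\to\hom(Y\otimes Y,\Z)$ identifies $\pi_0Q_d(F[-n])$ with the subgroup of $\Gamma_{n+1}(F)$ with zero bilinear form, which is additive in $F$.
\end{proof}

The algebraic cobordism category $\Cob(Q_d)$ of \cite{CDH2} has as objects the Poincar\'e objects $(x,q)$ for $Q_{2n}$, and as morphisms the Poincar\'e cobordisms $x'\leftarrow Y\to x$. By definition $\GW(Q_d)=\Omega B\Cob(Q_d)$.

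\begin{definition}
Let $\cA\subset\Cob(Q_d)$ have the objects $x\simeq F[-n]$, and the morphisms for which $Y$ is equivalent to a free complex in degrees $n$ and $n+1$. Put $\cN^\alg(x)=\cA(0,x)$ and $\cM^\alg=\cA(0,0)$.
\end{definition}

We need three results about these categories.

\begin{enumerate}[(i)]
\item The parametrised surgery theorem of Hebestreit and Steimle \cite[\S1.3]{HS} concerns a Poincar\'e category with an exhaustive weight structure, of dimension $\delta$. The subcategory $\Cob^{m,p}$ of $m$-connective cobordisms between $p$-connective objects has the same classifying space as $\Cob$, provided that $2m\leq\delta+1$, $2p\leq\delta+1$, $p\leq m+1$, and the linear part is $(p-1)$-connective on the heart. Take the heart to consist of the $F[-n]$. Then $Q_d$ has dimension $-1$, its linear part is connective on the heart, and $\cA=\Cob^{-1,0}$. Hence $\Omega B\cA\simeq\GW(Q_d)$.

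\item The weight theorem \cite[\S1.2]{HS} says that if the duality preserves the heart and the Poincar\'e structure is connective on it, then $\GW$ is the group completion of the space of Poincar\'e objects in the heart. By Lemma~\ref{lem:Q} this applies to $Q_{d+1}$, with heart the $F[-n-1]$.

\item There is the Bott--Genauer fibre sequence \cite{CDH2}
\begin{equation}\label{eq:BG}
\GW(Q_{d+1})\lra K(\Z)\xrightarrow{\ \hyp\ }\GW(Q_d).
\end{equation}
\end{enumerate}

We also use algebraic surgery \cite[\S2.4]{CDH2}. A \emph{surgery datum} on $x$ is a map $T\to x$ with a null-homotopy of $q|_T$. Cobordisms $x'\leftarrow Y\to x$ correspond to surgery data, by $T=\fib(Y\to x')$. Conversely $x'=T^\perp/T$, where $T^\perp$ is the fibre of the map from $x$ to the dual of $T$.

Given $T\to T_1\to x$, extending the null-homotopy over $T_1$ amounts to a lift $T_1\to T^\perp$ under $T$ together with a null-homotopy of the form on $T_1/T$. So surgery data on $x$ under $T$ are the same as surgery data $T_1/T$ on $x'$. In other words, factorisations of cobordisms correspond to maps of surgery data.

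\subsection{The cochain functor}

A $k$-simplex of the nerve of $\cC$ is a manifold $W\subset[t_0,t_k]\times D\times\R^N$ which is cylindrical near levels $t_0\leq\dots\leq t_k$. We include a tubular neighbourhood which is cylindrical near these levels and near $\partial_vW$; as $N\to\infty$ this is a contractible choice. Let $W_{ij}$ be the part over $[t_i,t_j]$, and put $X_{ij}=W_{ij}/\partial_vW_{ij}$. The Pontryagin--Thom collapse gives strictly compatible maps
\[
[t_i,t_j]_+\wedge S^{2n+N}\lra\T_N\wedge X_{ij}.
\]
As intervals are contractible, these define a point of $\Omega^{\infty+2n}\lim_{ij}\T\otimes X_{ij}$. By \eqref{eq:construction} we obtain a $2n$-dimensional form on the diagram $\widetilde C^*(X_{ij})$. Restrict it to the truncation
\[
Y_{ij}=\tau_{\geq-n-1}\widetilde C^*(X_{ij})\simeq\widetilde C^*(W_{ij}),
\]
which is a free complex in degrees $n$ and $n+1$, and in degree $n$ if $i=j$. By Mayer--Vietoris and Lefschetz duality, this is a Poincar\'e object of the $k$th term of the hermitian $Q$-construction which defines $\Cob(Q_d)$. The construction is simplicial, so it gives a functor
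\[
\sigma:\cC\lra\cA.
\]
The pinch map $X_{ij}(W\nat W')\to X_{ij}(W)\vee X_{ij}(W')$ carries the collapse map to the sum of the two collapse maps, and is an equivalence on truncated cochains. Hence $\sigma$ is monoidal. We write $\cN^\alg(P)$ for $\cN^\alg(\sigma P)$. The right-hand maps in Theorems~\ref{thm:A} and~\ref{thm:B} are $\Omega B\sigma$.

\subsection{Normal bundles of spheres}\label{sec:normal}

Let $M$ be a compact $m$-manifold whose stable tangent bundle is lifted to $\X$. Its fundamental class and \eqref{eq:construction} give a form $q_M$ on $C^*(M,\partial M)$, natural for codimension zero embeddings. We restrict it to homology classes using Poincar\'e duality. If $m=2k$ and $k\geq n$, this gives a function $q_M:H_k(M)\to\Gamma_k$. The bilinear part of $q_M(x)$ is $x\cdot x$, and its linear part is the image of $x$ under $H_k(M)\to H_k(\X)\to\pi_k\Lambda$. If $m=d$, we obtain a homomorphism
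\[
\alpha_M:H_{n+1}(M)\lra\Pi.
\]
An embedded sphere $S^k\subset M$ has a \emph{normal invariant} $\nu\in\pi_k(\X_{m-k})$, formed using the standard stable framing of $S^k$.

\begin{lemma}\label{lem:normal}\
\begin{enumerate}[(i)]
\item For $k\in\{n,n+1\}$ there is an isomorphism $h:\pi_k(\X_k)\to\Gamma_k$ such that $q_M([S])=h(\nu(S))$ for every embedded $k$-sphere $S$ in a $2k$-manifold $M$.
\item There is an exact sequence $\pi_{n+1}(S^n)\to\pi_{n+1}(\X_n)\to\Pi\to0$, in which $\nu(S)$ maps to $\alpha_M([S])$ for every embedded $(n+1)$-sphere $S$ in a $d$-manifold $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $k\geq n$, define $h(\xi)$ by evaluating the form of the disc bundle of $\xi$ on the zero section. The formula in (i) holds by naturality, and taking connected sums of disjoint spheres shows that $h$ is additive.

Let $k\in\{n,n+1\}$, and let $C$ be $\Z$ or $\Z/2$ according as $k$ is even or odd. The homotopy sequences of $O/O(k)\to\X_k\to\X$ and of \eqref{eq:Q} read
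\begin{gather*}
\pi_{k+1}\X\xrightarrow{\ \partial\ }C\lra\pi_k(\X_k)\lra\pi_k\X\lra0,\\
\pi_{k+1}\Lambda\xrightarrow{\ \partial'\ }C\lra\Gamma_k\lra\pi_k\Lambda\lra0.
\end{gather*}
The map $h$ covers the Hurewicz isomorphism $\pi_k\X\cong\pi_k\Lambda$. The first copy of $C$ is generated by $[TS^k]$, the normal invariant of the diagonal in $S^k\times S^k$. The form vanishes on the two factors, so its value on the diagonal is the cross term, which generates the second copy of $C$. It remains to show that $\partial\neq0$ whenever $\partial'\neq0$.

The map $\partial'$ factors through $\pi_{k+1}\Z^{tC_2}$, so it vanishes for $k$ even. Let $k$ be odd and $\partial'\neq0$. The maps $\pi_{k+1}(\X_{k+1})\to\pi_{k+1}\X\to\pi_{k+1}\Lambda$ are onto. So there is a $\xi\in\pi_{k+1}(\X_{k+1})$ for which the linear part of $h(\xi)$ is non-zero in $\pi_{k+1}\Z^{tC_2}=\Z/2$. By the definition of $Q^\Lambda$ as a pullback, the bilinear part of $h(\xi)$ is odd. This is the Euler number of $\xi$. Hence $w_{k+1}(\xi)\neq0$, and so $\partial\neq0$.

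For (ii), $h$ identifies $\Pi$ with the kernel of the Euler number on $\pi_{n+1}(\X_{n+1})$, so the sequence is that of the fibration $S^n\to\X_n\to\X_{n+1}$. Naturality of \eqref{eq:construction} for the pushout square defining $\Sigma X$ shows that the inclusion $\Pi\subset\Gamma_{n+1}$ carries $\alpha_M$ to $q_{M\times I}$, up to a sign which we absorb into the sequence. Now apply (i).
\end{proof}

In particular $\Uni$ is the space of Poincar\'e objects $F[-n-1]$ for $Q_{d+1}$, so the weight theorem gives
\begin{equation}\label{eq:weight}
\Omega B\,\Uni\simeq\GW(Q_{d+1}).
\end{equation}

We shall use the following obstruction theory, in which the difference between $BO(d)$ and $BO$ is invisible. Let $k\in\{n,n+1\}$, and suppose we are given a $\theta$-embedding of the attaching region of a handle $D^k\times D^{d-k}$ into $\partial M$. A neatly embedded disc with the right boundary is the core of a $\theta$-embedding of the handle if and only if an obstruction in $\pi_k(\X_{d-k})$ vanishes. The obstruction is the difference of the classifying maps of the two normal bundles. Tubing the disc to an embedded sphere adds the normal invariant of that sphere. For $k=n$ the obstruction group is zero.

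\subsection{Group completion}

Let $\cG$ be a homotopy commutative monoid, and $u\in\cG$ an element such that $\pi_0\cG[u^{-1}]$ is a group. For a right $\cG$-space $X$, put
\[
X^\st=X\otimes_\cG\Omega B\cG=\fib(X\moddd\cG\to B\cG).
\]
The group completion theorem in the form of \cite{RW} says that $\cG_\infty\to\Omega B\cG$ is acyclic. The same holds in general for the telescope of a cofinal sequence of elements. Applying $X\otimes_\cG-$ and comparing fibrations over $B\cG$ gives the following.

\begin{lemma}\label{lem:gc}
The map $X_\infty\to X^\st$ is acyclic. If an equivariant map $X\to X'$ induces a homology equivalence $X_\infty\to X'_\infty$, then $X\moddd\cG\to X'\moddd\cG$ is a homology equivalence.\qed
\end{lemma}

\section{Spaces of algebraic null-bordisms}\label{sec:algebra}

A point $A\in\cN^\alg(x)$ is a map $Y\to x$ with a null-homotopy of $q|_Y$, subject to Poincar\'e duality. Put $R=H^n(Y)$, and let $L$ and $H$ be the image and kernel of $R\to H^n(x)$. The null-homotopy restricts to $R[-n]$, and then to $H[-n]$, on which $q$ vanishes tautologically. So it defines an element
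\[
\alpha_A\in\pi_1Q_{2n}(H[-n])=\Hom(H,\Pi).
\]
If $A=\sigma(N)$, then $H=H_{n+1}(N)$ and $\alpha_A=\alpha_N$.

\begin{definition}
Call $A$ \emph{flat} if $H^{n+1}(Y)$ is free and $\alpha_A=0$. Let $\cU^\alg\subset\cM^\alg$ be the submonoid of flat elements. A \emph{refined Lagrangian} $\ell=(L,\omega)$ of $x$ is a subgroup $L=L^\perp\subset H^n(x)$ together with a homotopy class $\omega$ of null-homotopies of $q|_{L[-n]}$.
\end{definition}

If $A$ is flat, duality gives an exact sequence
\[
0\lra H^{n+1}(Y)^\vee\lra R\lra H^n(x)\lra R^\vee,
\]
so $L=L^\perp$. By Lemma~\ref{lem:Q} the null-homotopies on $R[-n]$ form a discrete torsor over $\Hom(R,\Pi)$. The condition $\alpha_A=0$ says that the given one is pulled back from a unique $\omega$ on $L[-n]$. Thus $A$ determines a refined Lagrangian. Let $\cN^\alg(x,\ell)$ be the space of flat null-bordisms which determine $\ell$, and let $\cP=\coprod_gBGL_g(\Z)$.

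\begin{proposition}\label{prop:alg}
The map $\cN^\alg(x,\ell)\to\cP$ given by $A\mapsto H$ has non-empty connected fibres. It becomes a homology equivalence after forming telescopes along $\hyp(\Z[-n])$ and $\Z$.
\end{proposition}

\begin{proof}
We factor the map into three. First, the groupoid of surjections $R\to L$ maps to $\cP$, with fibre $K(\Hom(L,H),1)$.

Fix such a surjection. With $\omega$ it gives a surgery datum $R[-n]\to x$. The result $x'$ of the surgery has cohomology $H$ in degree $n-1$ and $H^\vee$ in degree $n+1$, and no other. By \S\ref{sec:chains}, the points of $\cN^\alg(x,\ell)$ over $R\to L$ are the null-bordisms $Y'\to x'$ in which $Y'=Y/R[-n]$ is a free group in degree $n+1$. Such a null-bordism consists of a section of the truncation $x'\to H^\vee[-n-1]$ and a null-homotopy of the form on it. Non-degeneracy is automatic, by Poincar\'e duality for $x'$.

The sections form a torsor over
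\[
\Map(H^\vee[-n-1],H[1-n])=K(H\otimes H,2).
\]
The form on a section lies in $\Omega^\infty Q_{2n}(H^\vee[-n-1])=K(\Gamma_{n+1}(H^\vee),2)$. Its null-homotopies therefore form a torsor over $K(\Gamma_{n+1}(H^\vee),1)$.

Our map is thus a composite of three fibrations, compatible with stabilisation. The fibres of each are torsors over $K(G(H),i)$, where $i\geq1$ and $G$ is a covariant polynomial functor with $G(0)=0$. In particular they are connected.

Betley's theorem \cite{Betley} says that $\colim_gH_*(GL_g(\Z);G(\Z^g))=0$ for every such functor $G$. We claim that each stage of the tower has the same stable homology as $\cP$, with coefficients in any polynomial functor $G'(H)$. Suppose this holds for one stage. The Serre spectral sequence for the next has coefficients $H_j(K(G(H),i);G'(H))$. For $j>0$ this is a polynomial functor of $H$ which vanishes at $0$. So only the row $j=0$ is stably non-zero, and the claim follows.
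\end{proof}

\begin{corollary}\label{cor:alg}
The space $\cN^\alg(x,\ell)\moddd\cU^\alg$ is acyclic. The map $H\mapsto\hyp(H[-n])$ induces an equivalence $K(\Z)\simeq\Omega B\cU^\alg$.
\end{corollary}

\begin{proof}
We have $\cU^\alg=\cN^\alg(0,0)$, and $\hyp$ is a section of $\cU^\alg\to\cP$. This gives the second claim. Acting on a point with $H=0$ gives an equivariant map $\cU^\alg\to\cN^\alg(x,\ell)$ over $\cP$, to which Lemma~\ref{lem:gc} applies.
\end{proof}

\section{Spaces of manifolds with embedded spheres}\label{sec:geometry}

Let $\Sigma$ be a contractible object of $\cC$. Call $W\in\cC(\Sigma,P)$ \emph{flat} if $\sigma(W)$ is flat, that is, if $H_n(W)$ is free and $\alpha_W=0$. Let $\cU(\Sigma)\subset\cN(\Sigma)$ be the subspace of flat cobordisms.

\subsection{Embedding discs}

\begin{lemma}\label{lem:complement}
Let $U$ be a morphism between contractible objects. Let $Y\subset U$ meet $\partial U$ in a disc, and be a subcomplex of dimension at most $n+1$, or such a complex with part of it thickened. Suppose that $H_*(Y)$ is free and that $H_j(Y)\to H_j(U)$ is split injective for $j=n,n+1$. Then $U-Y$ is $(n-1)$-connected, and $\pi_n(U-Y)\to\pi_n(U)$ is injective.
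\end{lemma}

\begin{proof}
The complement is simply connected because the codimension is at least $n\geq3$. Duality identifies $H_j(U)\to H_j(U,U-Y)$ with the restriction $\widetilde H^{d-j}(U)\to\widetilde H^{d-j}(Y)$, for $0<j<d$. The target is zero for $j<n$, and the map is onto for $j=n,n+1$. Now use the long exact sequence and the Hurewicz theorem.
\end{proof}

The next lemma is a version of the light bulb trick. It rests on the fact that neat embeddings of $D^n$ in a simply connected $(2n+1)$-manifold which are homotopic relative to the boundary are isotopic relative to the boundary \cite{Haefliger,Hudson}.

\begin{lemma}\label{lem:disc}
Let $N$ be a simply connected $d$-manifold, and $e\subset\partial N$ an embedded $n$-sphere which is null-homotopic in $N$.
\begin{enumerate}[(i)]
\item Suppose that $e$ meets an embedded $n$-sphere $f\subset\partial N$ transversely in one point, where $f$ has trivial normal bundle and infinite order in $H_n(N)$. Then $e$ bounds a neatly embedded disc in $N$.
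\item In any case, $e$ bounds a neatly embedded disc in $N\nat U_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose a neighbourhood $S^n\times D^n$ of $f$ which meets $e$ in $\{*\}\times D^n$. Attach a handle $D^{n+1}\times D^n$ along it to obtain $N^+$, and let $\Delta_0=\{0\}\times D^n$ be the cocore. The rest of $e$, extended radially to $\partial\Delta_0$, is a disc $\Delta\subset\partial N^+$. Pushing its interior into $N^+$ gives a neat disc $\Delta_1$, which agrees with $\Delta_0$ near the boundary and cobounds with $\Delta$ an embedded $(n+1)$-disc.

Since $e$ is null-homotopic, $\Delta_1$ is homotopic to $\Delta_0$, and hence isotopic to it. So $\Delta\cup\Delta_0$ bounds an embedded $(n+1)$-disc. Removing a thin neighbourhood of $\Delta_0$ gives a neat disc in $N$. Its boundary is $e$ with $\{*\}\times D^n$ replaced by the graph of a map $g:(D^n,\partial D^n)\to(S^n,*)$. Then $[e]+\deg(g)[f]=0$ in $H_n(N)$, so $\deg g=0$. The boundary is therefore isotopic to $e$.

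(ii) Apply (i) in $N\nat(S^n\times D^{n+1})$ to the band sum of $e$ with a meridian, taking $f$ to be a longitude. Attaching an $(n+1)$-handle along a parallel meridian produces $N\nat U_1$, in whose boundary the band sum is isotopic to $e$.
\end{proof}

\subsection{Splitting off summands}\label{sec:splitting}

Give $U_1$ the framing which stably agrees with the product of the standard stable framings of the two spheres. It exists because $U_1$ has a spine of dimension $n+1$. The spheres $S^n\times\{*\}$ and $\{*\}\times S^{n+1}$ have zero normal invariant. The graph of the Hopf map $\eta:S^{n+1}\to S^n$ has normal bundle $\eta^*TS^n$. Its normal invariant is the image of $\eta$, which generates the kernel of $\pi_{n+1}(\X_n)\to\Pi$.

The framing of $\partial U_1$ differs from that of the boundary of the cube by an element of $\ker(\pi_{2n}SO(d)\to\pi_{2n}SO)$, a group of order at most two. So $U_2$ defines a flat morphism $u:D\to D$. Call a morphism between contractible objects \emph{elementary} if it is the boundary connected sum of a cylinder with $U_1$. Every contractible object is both the source and the target of an elementary morphism. Up to an invertible morphism, the composite of two of them is the sum of a cylinder with $u$.

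\begin{proposition}\label{prop:split}
Every flat morphism $W:\Sigma\to\Sigma'$ between contractible objects is a composite of elementary and invertible morphisms.
\end{proposition}

\begin{proof}
We use induction on the rank of $H_n(W)$. If it is zero, $W$ is invertible. Otherwise choose a $\theta$-embedding of $S=S^n\times D^{n+1}\subset U_1$ into $W$ representing a primitive class, and join it to $\Sigma'$ by a tube. By Lemma~\ref{lem:complement}, the meridian of $S$ is null-homotopic in the complement. The longitude has infinite order there, so the meridian bounds an embedded disc by Lemma~\ref{lem:disc}(i).

Adding the meridian disc of $S$ gives an embedded sphere. As $W$ is flat, its normal invariant is that of the graph of a map $g:S^{n+1}\to S^n$, by Lemma~\ref{lem:normal}(ii). Take $g$ to be constant on the hemisphere $D^{n+1}$. Then the union of $S$ with a neighbourhood of the graph of $g$ in $U_1$ admits a $\theta$-embedding into $W$. The complement of this union in $U_1$ is an $h$-cobordism, so $U_1$ itself admits a $\theta$-embedding. Its complement is flat and of smaller rank.
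\end{proof}

It follows that $\cU(D)$ is the monoid $\cU$ of Definition~\ref{def:monoids}. The two-out-of-six property, applied to three consecutive elementary morphisms, gives the following.

\begin{corollary}\label{cor:flat}
Composition with a flat morphism $\Sigma\to\Sigma'$ induces a homology equivalence $\cU(\Sigma)_\infty\to\cU(\Sigma')_\infty$. In particular $\pi_0\cU[u^{-1}]$ is a group.\qed
\end{corollary}

\subsection{Forgetting embedded spheres}

Call a $\theta$-manifold $Z$ \emph{standard} if it is a boundary connected sum of copies of $U_1$ and of its submanifolds $S^n\times D^{n+1}$ and $D^n\times S^{n+1}$. Let $\cU(\Sigma,Z)$ be the moduli space of pairs $(U,\phi)$, where $U\in\cU(\Sigma)$ and $\phi:Z\to U$ is a $\theta$-embedding which is split injective on homology. We require $\phi$ to send a marked disc in $\partial Z$ to a fixed disc in $\Sigma$, and the rest of $Z$ to the interior. The monoid $\cU$ acts by precomposition.

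\begin{theorem}\label{thm:forget}
For every standard $Z$, the map $\cU(\Sigma,Z)_\infty\to\cU(\Sigma)_\infty$ is a homology equivalence.
\end{theorem}

We first record a discretisation argument from \cite[\S5]{GRW18}.

\begin{lemma}\label{lem:discrete}
Let $V$ be a Hausdorff space, and let $V_p\subset V^{p+1}$ be open subsets closed under deleting entries. Suppose that for every simplex $s$, including the empty one, the semi-simplicial set $\{s'\mid(s,s')\in V_\bullet\}$ is contractible. Then $|V_\bullet|$ is weakly contractible.
\end{lemma}

\begin{proof}
Let $D_{p,q}$ be $V_{p+q+1}$ with the last $q+1$ entries made discrete. The map $|D_{p,\bullet}|\to V_p$ is a Serre microfibration with contractible fibres, hence a weak equivalence \cite[Proposition 2.8, Corollary 2.9]{GRW18}. So $|D_{\bullet,\bullet}|\to|V_\bullet|$ is a weak equivalence. By linear interpolation in $\Delta^{p+q+1}$, it is homotopic to a map which factors through the realisation of the discrete $V_\bullet$. That space is contractible.
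\end{proof}

Let $\{k,l\}=\{n,n+1\}$ and $S=S^l\times D^k_-\subset U_1$, where $D^k_\pm$ are the hemispheres of $S^k$. For $t$ in an open arc of $S^l$, let $v_t=\{t\}\times D^k_+$. Let $J_p\subset U_1$ be the union of $S$ with thin neighbourhoods of $p+1$ such discs. The complement of $J_p$ in $S^l\times S^k$ is $(S^l-\{p+1\text{ discs}\})\times D^k_+$. This is an unknotted handlebody inside the ball $(S^l-\{\text{one disc}\})\times D^k_+$. Hence $J_0\cong U_1$, and $J_p$ is the sum of $U_1$ with $p$ copies of $D^l\times S^k$ standardly embedded in a disc. In particular $J_p$ is standard.

Fix $(U,\phi)\in\cU(\Sigma,Z\nat S)$. A \emph{vertex} is a pair $(t,v)$, where $v$ is a neatly embedded disc in the complement of $\phi$ with boundary $\phi(\partial v_t)$. It is equipped with a normal framing and a path of $\theta$-structures to that of $v_t$, both standard on the boundary. A vertex determines a sphere $\hat v=v\cup\phi(\{t\}\times D^k_-)$.

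Let $V_p(U,\phi)$ be the space of sequences of $p+1$ vertices with $t_0<\dots<t_p$, whose discs are disjoint, and whose spheres define a split injection
\begin{equation}\label{eq:indep}
H_k(Z\nat S)\oplus\Z^{p+1}\lra H_k(U).
\end{equation}
Thickening the discs identifies the moduli space of triples $(U,\phi,s)$, $s\in V_p(U,\phi)$, with $\cU(\Sigma,Z\nat J_p)$.

\begin{proposition}\label{prop:contractible}
The space $\colim_j|V_\bullet(U\circ u^j,\phi)|$ is weakly contractible.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:discrete} in the non-compact manifold $U\circ u^\infty$. Call a copy of $U_1$ in $u^\infty$ \emph{fresh} if it lies beyond everything chosen so far. Fix a simplex $s$. The semi-simplicial set in the lemma is an ordered simplicial complex, and we must contract a finite subcomplex of it, with vertices $v_1,\dots,v_r$.

\textbf{Step 1.} We replace the $v_i$ one at a time. Let $v_i'$ be a close parallel copy of $v_i$, at a new value of $t$, tubed to the standard $k$-sphere in a fresh $U_1$. The tube follows an arc which misses the other discs. After a perturbation, $v_i'$ is in general position with respect to all of them. The obstruction of \S\ref{sec:normal} is unchanged, so $v_i'$ can be made a vertex.

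The disc $v_i'$ is disjoint from $v_i$ and from every disc disjoint from $v_i$. The class of $\hat v_i'$ has coefficient one on a summand where all the other classes have coefficient zero. So $v_i'$ can be added to any simplex of the subcomplex which contains $v_i$, and replacing $v_i$ by $v_i'$ does not change the homotopy class of the inclusion. After $r$ replacements the discs are in general position. Moreover the spheres of all $r$ vertices and of $s$ jointly satisfy \eqref{eq:indep}.

\textbf{Step 2.} Let $Y$ be the union of the image of $\phi$ with all these discs. If $k=n$, the discs are disjoint. If $k=n+1$, they meet in disjoint double circles, each of which adds a wedge summand $S^1\vee S^2$ to the homotopy type of $Y$. Since $n\geq3$, in both cases $H_n(Y)$ and $H_{n+1}(Y)$ are as if the discs were disjoint. So Lemma~\ref{lem:complement} applies to $Y$.

Choose $t$ larger than all the values used. The sphere $\phi(\partial v_t)$ bounds a disc in $\phi(S)$, so by that lemma it is null-homotopic in the complement of $Y$. If $k=n$, it bounds an embedded disc $v$ there by general position, and there is no obstruction to making $v$ a vertex.

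If $k=n+1$, it bounds an embedded disc $v$ by Lemma~\ref{lem:disc}(ii), using a fresh $U_1$. The obstruction to making $v$ a vertex is $\nu(\hat v)$, which maps to zero in $\Pi$ by flatness. So we can remove it by tubing $v$, if necessary, to the graph of $\eta$ in a fresh $U_1$.

Finally tube $v$ to the standard $k$-sphere in one more fresh $U_1$. The resulting vertex can be added to every simplex of the subcomplex, and so cones it off.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forget}]
Let $C(\Sigma,Z)$ be the mapping cone of the map induced on chains. It is acyclic when $Z$ is a disc. Let $\Sigma'\to\Sigma$ be elementary. Removing the image of $U_1$ gives $\cU(\Sigma,Z\nat U_1)\simeq\cU(\Sigma',Z)$, so Corollary~\ref{cor:flat} gives
\begin{equation}\label{eq:cone}
C(\Sigma,Z\nat U_1)\simeq C(\Sigma',Z).
\end{equation}
By Proposition~\ref{prop:contractible}, $\cU(\Sigma,Z\nat S)_\infty$ is the realisation of $\cU(\Sigma,Z\nat J_\bullet)_\infty$, as a space over $\cU(\Sigma)_\infty$. This gives a spectral sequence
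\[
E^1_{p,j}=H_jC(\Sigma,Z\nat J_p)\Longrightarrow H_{p+j}C(\Sigma,Z\nat S).
\]
Suppose that $H_jC(\Sigma,Z)=0$ for all $j<i$ and all $\Sigma$ and $Z$; this is true for $i=0$. Then $H_iC(\Sigma,Z\nat S)$ is a quotient of $E^1_{0,i}=H_iC(\Sigma,Z\nat U_1)$. By \eqref{eq:cone} and induction on the number of summands of $Z$, all the groups $H_iC(\Sigma,Z)$ vanish.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Realising Lagrangians}

For a refined Lagrangian $\ell$ of $\sigma P$, write $\cN^\alg(P,\ell)$ for $\cN^\alg(\sigma P,\ell)$, and let $\cN(P,\ell)\subset\cN(P)$ be its preimage.

\begin{lemma}\label{lem:cap}
There are contractible objects $\Sigma$ and $\Sigma'$, and morphisms $\overline K:\Sigma'\to P$ and $K:P\to\Sigma$, with the following properties.
\begin{enumerate}[(i)]
\item $\sigma(\overline K)$ lies in $\cN^\alg(P,\ell)$ and has $H=0$.
\item $\sigma(K)\circ A$ is flat for every $A\in\cN^\alg(P,\ell)$.
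\item Composition with $K$ identifies $\cN(P,\ell)$ with $\cU(\Sigma,Z)$, where $Z$ is a sum of copies of $S^n\times D^{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=(L,\omega)$, with $L$ of rank $a$, and regard $L$ as a subgroup of $H_n(P)$. By the Whitney trick, a basis of $L$ is represented by disjoint embedded spheres. Their normal invariants vanish by Lemma~\ref{lem:normal}(i). Choosing null-homotopies allows us to attach $(n+1)$-handles to them, with $\theta$-structures. This gives $K:P\to\Sigma$, with $\Sigma$ contractible. The cobordism $\sigma(K)$ has underlying complex $L[-n]$, and determines a refinement $\omega_K$ of $L$.

Seen from $\Sigma$, the handles are $n$-handles attached along an unlink. So $K$ is the sum of a cylinder with $Z=\natural^aS^n\times D^{n+1}$, and the $\theta$-structure on $Z$ can be taken to be standard because $\pi_n(\X_{n+1})=0$. The inclusion $Z\subset U_a$ gives $\overline K:\Sigma'\to P$ such that $K\circ\overline K$ is the sum of a cylinder with $U_a$.

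Let $A$ be flat, with refined Lagrangian $(L,\omega_A)$. The composite $\sigma(K)\circ A$ has underlying complex $Y\times_{\sigma P}L[-n]$. Its cohomology in degree $n$ is $R$. In degree $n+1$ it is an extension of $H^{n+1}(Y)$ by $H^n(P)/L$, hence free. Its invariant $\alpha$ is the composite
\begin{equation}\label{eq:difference}
R\lra L\xrightarrow{\ \omega_A-\omega_K\ }\Pi.
\end{equation}

Conversely, let $N$ be a cobordism from a contractible object to $P$. Suppose that $U=K\circ N$ is flat and that $H_n(K)\to H_n(U)$ is split injective. Then $H^{n+1}(N)\cong H_n(U,K)$ is free, and $\alpha_N$ is a restriction of $\alpha_U$, so $N$ is flat. Since $H^n(U)\to H^n(K)=L$ is onto, the Lagrangian of $N$ contains $L$, and so equals it. By \eqref{eq:difference} its refinement is $\omega_K$. In view of Lemma~\ref{lem:complement}, this proves all three claims with $\omega_K$ in place of $\omega$.

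It remains to arrange that $\omega_K=\omega$. Change the $i$th null-homotopy by $\xi_i\in\pi_{n+1}(\X_n)$, obtaining $K'$. The standard $(n+1)$-spheres of $K\circ\overline K$ become spheres in $K'\circ\overline K$ with normal invariants $\pm\xi_i$. By \eqref{eq:difference}, the value of $\omega_K-\omega_{K'}$ on the $i$th basis vector is the image of $\pm\xi_i$ in $\Pi$. These values are arbitrary by Lemma~\ref{lem:normal}(ii).
\end{proof}

Consider the functor $P\mapsto\pi_0(\cN^\alg(P)\moddd\cU^\alg)$ on $\cC$. By Corollary~\ref{cor:alg}, its elements represented by flat null-bordisms are exactly the refined Lagrangians. Let $\cL$ be the full subcategory of its category of elements on the pairs $(P,\ell)$. Both $\cN^\alg(P,\ell)$ and $\cN(P,\ell)$ are functors on $\cL$. Let $\cL_0\subset\cL$ be the full subcategory on which $\cN(P,\ell)$ is non-empty.

\begin{proposition}\label{prop:acyclic}
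The category $\cL_0$ is a union of components of $\cL$, and $\cN(P,\ell)\moddd\cU$ is acyclic for $(P,\ell)\in\cL_0$.
\end{proposition}

\begin{proof}
Let $W:(P_1,\ell_1)\to(P_2,\ell_2)$ be a morphism, and apply Lemma~\ref{lem:cap} to both objects. If the source is in $\cL_0$, so is the target. If the target is in $\cL_0$, then $\cU(\Sigma_2)$ is non-empty. The morphism $K_2\circ W\circ\overline K_1:\Sigma_1'\to\Sigma_2$ is flat, so $\cU(\Sigma_1')$ is non-empty by Corollary~\ref{cor:flat}. Composing with $\overline K_1$ shows that the source is in $\cL_0$.

For $(P,\ell)\in\cL_0$, a point of $\cU(\Sigma)$ gives equivariant maps
\[
\cN(P,\ell)\simeq\cU(\Sigma,Z)\lra\cU(\Sigma)\longleftarrow\cU.
\]
They are homology equivalences on telescopes, by Theorem~\ref{thm:forget} and Corollary~\ref{cor:flat}. Now apply Lemma~\ref{lem:gc}.
\end{proof}

\subsection{Removing torsion}

Let $\cE=\cC\times_\cA\cA_{0/}$ be the category of pairs $(P,A)$ with $A\in\cN^\alg(P)$. Let $\cE^f$ be the full subcategory on which $A$ is flat. Let $\cE^h\subset\cE^f$ be the full subcategory on which $H^{n+1}(Y)=0$; these are the algebraic handlebodies.

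\begin{proposition}\label{prop:cofinal}
For every $z\in\cE$, the categories $\cE^h_{/z}$ and $\cE^f_{/z}$ are weakly contractible. In particular $B\cE^h\simeq B\cE^f\simeq B\cE$.
\end{proposition}

\begin{proof}
It suffices to treat $\cE^h$. Indeed, the claim for $\cE^h$ says that it is coinitial in both $\cE$ and $\cE^f$, and then $\cE^f$ is coinitial in $\cE$ \cite[Proposition 4.1.1.3, Theorem 4.1.3.1]{HTT}.

Let $z=(P,A)$, let $Y$ be the underlying complex of $A$, and suppose that $H^{n+1}(Y)$ is generated by $r\geq1$ elements. Let $V$ be the morphism with target $D$ whose underlying manifold is the standard $\natural^rS^n\times D^{n+1}$. Then
\[
W_p=V^{\natural(p+1)}\nat(I\times P)
\]
defines a semi-simplicial object of $\cC_{/P}$. It is built from $P$ by attaching $p+1$ blocks of $r$ trivial $n$-handles. The surgery datum of $\sigma(W_p)$ is $T_p=T^{\oplus(p+1)}$, where $T=\Z^r[-n-1]$.

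Factorisations of $A$ through $\sigma(W_p)$ correspond to maps of surgery data $T_p\to Y$. Let $S_p$ be the space of those for which each summand $T$ surjects onto $H^{n+1}(Y)$. For these, $Y/T_p$ is concentrated in degree $n$. So we obtain a functor $\varphi:\mathcal I\to\cE^h_{/z}$ from the category of elements of $S_\bullet$. We show that $\mathcal I$ is weakly contractible and that $\varphi$ is cofinal.

\textbf{Step 1.} A point of $S_p$ consists of $p+1$ maps $T\to Y$ over $\sigma P$, and a path between two null-homotopies of the form on $T_p$. Such a path is a null-homotopy of a point of
\[
\Omega^\infty Q_d(T_p)=\prod_i\Omega^\infty Q_d(T)\times\prod_{i<j}\Map(T\otimes T,\Z[-d]).
\]
Hence $S_\bullet$ is $1$-coskeletal. The two kinds of factor are $K(\Gamma_{n+1}(\Z^r),1)$ and $K(\Z^{r^2},1)$, which are connected. The space $\Map(T,\sigma P)$ is also connected, so any map $T\to Y$ can be made a map over $\sigma P$. Thus $S_0$ is non-empty and $S_1\to S_0\times S_0$ is surjective on components. This says that $S_\bullet$ is a semi-simplicial hypercover of a point. Therefore $B\mathcal I=|S_\bullet|$ is contractible \cite[Theorem A.5.3.1]{SAG}.

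\textbf{Step 2.} Let $w\in\cE^h_{/z}$ be given by $W:(P'',A'')\to z$. The classifying space of $\mathcal I_{w/}$ is the realisation of a semi-simplicial space. Its $p$-simplices are the maps $W\to W_p$ in $\cC_{/P}$ for which the induced factorisation of $A$ lies in $S_p$. These are the $\theta$-embeddings of the $p+1$ blocks of handles into $W$, relative to $P$, such that the cores in each block generate $H^{n+1}(Y)$ under
\[
\pi_n(W,P)\cong H_n(W,P)\cong H^{n+1}(W,P'')\lra H^{n+1}(Y).
\]
The complement of the handles is automatically $(n-1)$-connected. The displayed map is onto, because $A''$ has no cohomology in degree $n+1$.

As in \S\ref{sec:geometry}, we record only the framed cores, and let the blocks be attached at any positions $t_0<\dots<t_p$ along an open arc. The cores are $n$-discs in a $(2n+1)$-manifold, and there is no obstruction to framing them. So by general position, for any finite set of blocks there is a further block, at a later position, disjoint from all of them. By Lemma~\ref{lem:discrete}, $\mathcal I_{w/}$ is weakly contractible. Hence $\varphi$ is cofinal.
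\end{proof}

\subsection{The fibre of the cochain functor}

\begin{proposition}\label{prop:fibre}
The sequence $B\cE\to B\cC\to B\cA$ is a homotopy fibre sequence.
\end{proposition}

\begin{proof}
Put $\Phi(x)=\colim_{P\in\cC}\cA(x,\sigma P)$, so that $\Phi(0)=B\cE$. By Quillen's Theorem~B, it suffices to show that $\Phi$ inverts every morphism in the component of $0$. Algebraic cobordisms can be reversed, so every object $x$ of this component admits a morphism $A_0:0\to x$. By two-out-of-three, it is enough to show that $\Phi$ inverts these.

Surgery on a map $F[-n-1]\to Y$ which is onto in degree $n+1$ turns $x$ into a Witt equivalent form which has a Lagrangian. As $\pi_n\Lambda=0$, the form on $x$ is even symmetric, skew-quadratic or symplectic. Its signature or Arf invariant vanishes, so it is hyperbolic. Thus $x\simeq\sigma P_0$, where $P_0$ is a sum of copies of $S^n\times S^n$.

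Next we show that the monoid $B\cE$ is grouplike. By Proposition~\ref{prop:cofinal}, each component contains an object $(P,A)$ of $\cE^h$. By Lemma~\ref{lem:cap}(i) and the connectedness in Proposition~\ref{prop:alg}, this object receives a morphism from some $(\Sigma',0)$ with $\Sigma'$ contractible. Coevaluation shows that $((\Sigma')^\vee,0)$ is an inverse.

Let $m:\Phi(0)\to\Phi(x)$ be induced by $P_0\nat-$. The composite $A_0^*\circ m$ is multiplication by $(P_0,A_0)$, hence an equivalence. On the other hand, duality gives a map
\[
\rho:\Phi(x)\simeq\colim_P\cA(0,\sigma(P_0^\vee\nat P))\lra\Phi(0).
\]
This is an equivalence, because $P_0^\vee\nat-$ is a right adjoint and therefore cofinal. The composite $\rho\circ m$ is multiplication by $(P_0^\vee\nat P_0,\sigma(\mathrm{coev}))$, so it too is an equivalence. Hence $m$ is an equivalence, and so is $A_0^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

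Let $\cF\subset\cC_{D/}$ be the full subcategory of flat cobordisms. It has an initial object. We have
\[
B\cF=\colim_{\cL_0}\cN(P,\ell),\qquad B\cE\simeq B\cE^f=\colim_\cL\cN^\alg(P,\ell),
\]
and $\cU$ and $\cU^\alg$ act on these spaces by precomposition. Passing to homotopy orbits gives a commutative square
\begin{equation}\label{eq:square}
\begin{CD}
B\cU\simeq B\cF\moddd\cU @>>> B\cE\moddd\cU^\alg\\
@VVV @VVV\\
B\cL_0 @>>> B\cL.
\end{CD}
\end{equation}
By Proposition~\ref{prop:acyclic} and Corollary~\ref{cor:alg}, the vertical maps are colimits of acyclic maps, hence acyclic. By Proposition~\ref{prop:fibre},
\[
B\cE\moddd\cU^\alg\simeq B\cU^\alg\times_{B\cA}B\cC.
\]
Both spaces in the top row therefore have solvable fundamental groups, and the vertical maps are equivalences. The bottom map is an inclusion of components, so
\[
B\cU\lra B\cU^\alg\times_{B\cA}B\cC
\]
is an equivalence onto a component. Taking loop spaces and using Corollary~\ref{cor:alg} gives the cartesian square. Its bottom map is the hyperbolic map precomposed with a shift, which is an automorphism of $K(\Z)$. By \eqref{eq:BG} and \eqref{eq:weight}, its fibre is $\Omega B\,\Uni$.\qed

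\subsection{Proof of Theorem \ref{thm:C}}

Let $\cL/P=\cL\times_\cC\cC_{/P}$. Composition gives equivariant maps
\[
\colim_{\cL_0/P}\cN(P',\ell')\lra\cN(P),\qquad\colim_{\cL/P}\cN^\alg(P',\ell')\lra\cN^\alg(P).
\]
The fibre of the first over $N$ is $B(\cF_{/N})$, which is contractible because there is an initial object. The fibre of the second over $A$ is $B(\cE^f_{/(P,A)})$, which is contractible by Proposition~\ref{prop:cofinal}. So both maps are equivalences. Passing to orbits as before gives acyclic maps
\[
\cN(P)\moddd\cU\lra B(\cL_0/P),\qquad\cN^\alg(P)\moddd\cU^\alg\lra B(\cL/P).
\]
The map $\cN(P)\moddd\cU\to\cN^\alg(P)\moddd\cU^\alg$ therefore induces a homology equivalence between the homotopy fibres over the basepoint of $B\cL$.

We identify these fibres using \eqref{eq:square}. The first is the fibre of $\cN(P)\moddd\cU\to B\cU$, namely $\cN(P)^\st$. The second is the fibre of $\cN^\alg(P)\moddd\cU^\alg\to B\cE\moddd\cU^\alg$, which is also the fibre of $\cN^\alg(P)^\st\to B\cE$. By Proposition~\ref{prop:fibre}, we obtain a homology equivalence
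\begin{equation}\label{eq:stable}
\cN(P)^\st\lra\cN^\alg(P)^\st\times_{\Omega_{0,\sigma P}B\cA}\Omega_{D,P}B\cC.
\end{equation}
A point of $\cN(P)$ identifies the two path spaces with $\GW(Q_d)$ and $\Omega^\infty\MT$. By Lemma~\ref{lem:gc} we may replace $(-)^\st$ by $(-)_\infty$ on both sides.\qed

\subsection{Proof of Theorem \ref{thm:A}}

All four corners commute with filtered colimits in $\X$. So we may assume that $\X$, and hence $\pi_0\cM$, is countable. Take $P=D$ in \eqref{eq:stable}. That map is then equivariant for the left action of $\cM$.

Let $A\in\cM^\alg$, and let $\overline A$ be the same complex $Y$ with the negative form. The class of $A\oplus\overline A$ in $\pi_0\GW(Q_d)$ is $\hyp[Y]$, which is zero because $\chi(Y)=0$. Since \eqref{eq:stable} is surjective on components, $A\oplus\overline A\oplus\sigma(u)^j$ lies in the image of $\pi_0\cM$ for some $j$. Thus a cofinal sequence in $\pi_0\cM$ is also cofinal in $\pi_0\cM^\alg$.

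Form the telescope of \eqref{eq:stable} along left multiplication by such a sequence. The telescopes of $\cM$ and $\cM^\alg$ map acyclically to their group completions. This remains true after applying $(-)^\st$, which does not change the group completions. Hence
\[
\Omega B\cM\lra\Omega B\cM^\alg\times_{\GW(Q_d)}\Omega^\infty\MT
\]
is a homology equivalence. It is a map of loop spaces, so it is a weak equivalence.\qed

\section{Applications}\label{sec:applications}

We spell out the results for $\X=BO(d)\langle n\rangle$ and for framings.

\begin{lemma}\label{lem:Borel}
In both cases, for $i>0$ the group $\pi_i(\Omega B\,\Uni)\otimes\Q$ is $\Q$ if $i+2n+2\equiv0\pmod4$, and is zero otherwise.
\end{lemma}

\begin{proof}
The homology of the unit component is the colimit of the homology of the groups $\Aut(F,\lambda,\mu)$, over a cofinal sequence of forms. If $\pi_{n+1}\X$ is finite, these groups have finite index in $\Aut(F,\lambda)$.

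Otherwise $\pi_{n+1}\X=\Z$ and $\lambda$ is symmetric. Then $\mu$ is determined by $\lambda$ and its linear part $F\to\Z$, which is dual to a vector $v$. We may choose the sequence so that $\lambda(v,v)\neq0$. The automorphism groups are then arithmetic subgroups of the orthogonal groups of $v^\perp$.

In every case we have arithmetic subgroups of symplectic groups ($n$ even) or orthogonal groups ($n$ odd), with $\Q$-rank tending to infinity. By Borel \cite{Borel}, their stable rational cohomology is a polynomial algebra on characteristic classes coming from the maximal compact subgroups. There is one generator in each positive degree congruent to $2$, respectively $0$, modulo $4$.
\end{proof}

\subsection{Diffeomorphism groups}

Let $\X=BO(d)\langle n\rangle$. On an $(n-1)$-connected manifold with spherical boundary, the space of $\theta$-structures relative to the boundary is empty or contractible. So $\Omega_0B\cU$ has the homology of $\operatorname{hocolim}_gB\Diff(U_g,\partial U_g)$. Recall that $H^*(\X;\Q)=\Q[p_j\mid n/4<j\leq n]$.

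\begin{MainCor}\label{cor:D}
Let $n\geq3$. Then $\lim_gH^*(B\Diff(U_g,\partial U_g);\Q)$ is the exterior algebra on the classes $\kappa_c$, of degree $|c|-2n-1$, where $c$ runs through a basis of
\[
\bigoplus_{4m>2n+2}H^{4m}(BO(d)\langle n\rangle;\Q)/\Q L_m.
\]
\end{MainCor}

\begin{proof}
The rational cohomology of $\Omega_0B\cU$ is the free graded-commutative algebra on the dual of its rational homotopy, which we compute. We have $\pi_i\MT\otimes\Q=H_{i+d}(\X;\Q)$. For $i=4m-d\geq3$, Theorem~\ref{thm:B} and Lemma~\ref{lem:Borel} give an exact sequence
\[
0\to\pi_i\Omega B\cU\otimes\Q\to H_{4m}(\X;\Q)\to\Q\to\pi_{i-1}\Omega B\cU\otimes\Q\to0.
\]
By Ebert's theorem \cite{Ebert}, $L_m$ vanishes on the image of the first map. The class $L_m$ is non-zero in $H^{4m}(\X;\Q)$, because this group is non-zero and every Pontryagin monomial occurs in $L_m$ with non-zero coefficient \cite{BB}. So the image is exactly the kernel of $L_m$, and the last group is zero.

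The only other positive degree which can contribute is $i=1$. There the rational homotopy injects into $H_{2n+2}(\X;\Q)$. The dual of that group is spanned by $L_{(n+1)/2}$ and $p_{(n+1)/4}^2$, whenever these are defined. Both vanish on a bundle over $S^1$ with fibre $\#^gS^n\times S^{n+1}$. For the first this is Ebert's theorem. For the second, $p_{(n+1)/4}$ vanishes on the fibre, so it has Serre filtration one and its square is zero.
\end{proof}

For $n\geq4$, Perlmutter's stability theorem \cite{Perlmutter} shows that this also computes $H^*(B\Diff(U_g,\partial U_g);\Q)$ in degrees at most $(g-4)/2$.

Hebestreit and Krannich suggested that $\Omega_0B\cU\to\Omega_0B\cM$ might be a rational equivalence; see \cite[\S1.3]{ER}. We confirm this when $n\not\equiv3\pmod4$. For such $n$, Corollary~\ref{cor:D} therefore also computes the rational cohomology of the infinite loop space of \cite{HP}.

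\begin{MainCor}
If $\pi_{n+1}\X$ is finite, then $\Omega_0B\cU\to\Omega_0B\cM$ is a rational equivalence.
\end{MainCor}

\begin{proof}
By Theorems~\ref{thm:A} and~\ref{thm:B}, it suffices to prove the same for $K(\Z)\to\Omega B\cM^\alg$. This map has a retraction, induced by $A\mapsto R=H^n(Y)$.

The homotopy groups of $\Lambda$ are finite, so those of $Q_d(Y)$ are finitely generated. In non-negative degrees they are rationally $R^\vee\otimes R$ in degree $0$, and a symmetric or exterior square of $R$ in degree $1$. The space $\Aut(A)$ is a fibre of $\Aut(Y)\to\Omega^\infty Q_d(Y)$, and on rational $\pi_1$ this map is the projection from $R\otimes R$ to that square.

It follows that $\pi_0\Aut(A)\to GL(R)$ has finite kernel and image of finite index. Also $\pi_1\Aut(A)\otimes\Q$ is a summand of $R\otimes R\otimes\Q$, and the higher homotopy groups are finite. By Borel's calculation and his vanishing theorem for non-trivial algebraic coefficients \cite{Borel}, the map $B\Aut(A)\to BGL(R)$ is a rational homology isomorphism in a range of degrees which tends to infinity with the rank of $R$. The group completion theorem finishes the proof.
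\end{proof}

\subsection{Framings}

If $\X$ is contractible, then $\MT$ is the $(-d)$-sphere, and $\Omega_0^\infty\MT$ is rationally trivial. Theorem~\ref{thm:B} and Lemma~\ref{lem:Borel} give the following.

\begin{MainCor}
Let $n\geq3$. The stable rational cohomology of the moduli space of framed manifolds $U_{2g}$, in the component of the standard framing, is a polynomial algebra with one generator in each positive degree $4m-2n-2$.\qed
\end{MainCor}

None of these generators is a generalised Miller--Morita--Mumford class. They are detected on the fibre $\Omega B\,\Uni$, which has no counterpart in even dimensions.

\end{document}
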